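# The contact Conley conjecture for prequantization bundles, and iterated symplectically degenerate maxima

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Reeb flow on a prequantization bundle has infinitely many simple closed orbits if the base has aspherical symplectic class, is Calabi–Yau, or is negative monotone and weakly monotone. We assume nothing about degeneracy, indices, fillings or the fundamental group. We also prove that, on any closed contact manifold, a symplectically degenerate maximum forces infinitely many closed orbits, even if it is an iterated orbit.

## 1. Introduction

Let $(B^{2m},\omega)$, $m\ge1$, be a closed connected symplectic manifold. Let $\pi:M\to B$ be a principal $\mathbb R/\mathbb Z$-bundle with a connection form $\alpha_0$ satisfying $d\alpha_0=\pi^*\omega$. Put $\xi=\ker\alpha_0$ and $c_1=c_1(TB)$.

The Hamiltonian Conley conjecture is now a theorem: every Hamiltonian diffeomorphism of $B$ has infinitely many periodic orbits, unless some $A\in\pi_2(B)$ has $\omega(A)>0$ and $c_1(A)>0$ [Hi, Gi, GG09, He, GG19]. The *contact Conley conjecture* asks for the analogue for Reeb flows on $(M,\xi)$; see [GGM15] and [GG15, §4]. The best previous results giving infinitely many closed orbits are the following.

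* Ginzburg–Gürel–Macarini [GGM15; GGM18, Thm. 6.4] treat all contact forms when $B$ is a $K(\pi,1)$ and $c_1(\xi)$ is atoroidal.
* Ginzburg–Shon [GS, Thm. 6.5] treat non-degenerate forms when $B$ is symplectically aspherical and $\pi_1(B)$ is torsion free.
* Xie [Xie] treats non-degenerate forms when $c_1|_{\pi_2}=0$ and either $\omega|_{\pi_2}=0$ or $H_{\rm odd}(B;\mathbb Q)=0$.

For negative monotone bases with $\omega|_{\pi_2}\neq0$, only finite lower bounds were known, for non-degenerate forms under index assumptions [GGM18, Xie].

**Theorem A.** *Assume one of the following:*

* *(a) $\omega|_{\pi_2(B)}=0$;*
* *(b) $c_1|_{\pi_2(B)}=0$;*
* *(c) $c_1=\kappa\omega$ on $\pi_2(B)$ with $\kappa<0$, and some compatible almost complex structure on $B$ has no non-constant holomorphic spheres.*

*Then every contact form with kernel $\xi$ has infinitely many simple closed Reeb orbits.*

The last condition in (c) holds for a generic structure if the minimal Chern number is at least $m-2$, that is, if $B$ is weakly monotone. Negative monotone bases that fail the condition are not treated here.

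If no $A\in\pi_2(B)$ has $\omega(A)>0$ and $c_1(A)>0$, then either (a) holds or $c_1=\kappa\omega$ on $\pi_2(B)$ with $\kappa\le0$. So we obtain the analogue of [GG19].

**Corollary.** *Let $B$ be weakly monotone, which is automatic if $\dim M\le7$. If $(M,\xi)$ has a Reeb flow with finitely many simple closed orbits, then some $A\in\pi_2(B)$ has $\omega(A)>0$ and $c_1(A)>0$.*

New examples include the simply connected circle bundles over K3 surfaces, over the quintic threefold, and over smooth hypersurfaces of general type in $\mathbb{CP}^3$ and $\mathbb{CP}^4$.

We follow the strategy of Ginzburg–Hein–Hryniewicz–Macarini [GHHM]: too few orbits force a symplectically degenerate maximum (SDM), and an SDM forces infinitely many orbits. They prove the second step for *simple* orbits on suitably fillable manifolds. Our first step produces iterated orbits. For these the second step was a conjecture, proved by Fernandes–Pering [FP] for orbits that are homologically non-torsion in a Liouville filling with $c_1=0$. We prove it in general.

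**Theorem B.** *Let $(M,\alpha)$ be any closed contact manifold of dimension $2n-1\ge3$. Let $y$ be an SDM of period $T$, simple or not. For every $\epsilon>0$ and all large integers $k$, there is a closed Reeb orbit with period in $(kT,kT+\epsilon]$. In particular, there are infinitely many simple closed orbits.*

Both proofs use only Hamiltonian Floer theory with classical transversality.

## 2. Conventions and standard facts

Coefficients are in $\mathbb Z/2$. On an exact symplectic manifold $(X^{2n},d\lambda)$ we set
$$i_{X_H}d\lambda=dH,\qquad \mathcal A_H(x)=\int x^*\lambda+\int H_t(x)\,dt .$$
The action increases with $s$ along solutions of $\partial_su+J(\partial_tu-X_H)=0$, and inputs are at $s=+\infty$. A small non-degenerate maximum has Conley–Zehnder index $n$. We write $\Delta$ for the mean index.

The following facts hold whenever the relevant solutions stay in a compact set; see [SZ, Gi, GG10, McL].

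**(F1)** Orbits with action in an interval $I$ generate a complex $CF^I(H)$, provided they are non-degenerate. If $H\ge H'$, a monotone homotopy gives a chain map $CF^I(H)\to CF^I(H')$, canonical and functorial up to chain homotopy. All solutions involved have energy at most $|I|$. If $H-H'$ is constant, the map sends each orbit to itself, or to zero if its action leaves $I$. If the endpoints of $I$ avoid the action spectrum throughout the homotopy, the map is an isomorphism on homology.

**(F2)** An isolated compact connected family $\Gamma$ of orbits has a local Floer homology, with these properties.

* For small perturbations of $(H,J)$, solutions of small energy with one end near $\Gamma$ stay near $\Gamma$.
* The homology is invariant under deformations that keep $\Gamma$ uniformly isolated. It depends only on the germ of the period map, up to a common shift of the degree and of $\Delta$.
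* For a Morse–Bott family it is $H_*(\Gamma)$, up to a shift [CFHW, Po]. For a $C^2$-small autonomous Hamiltonian, its degree $j$ part is the local Morse homology in degree $j+n$.
* If the linearized period maps along $\Gamma$ are conjugate, nearby orbits of a small perturbation have index in $[\Delta-n,\Delta+n]$. The endpoints can occur only if these maps are unipotent.

Let $y$ be an isolated closed Reeb orbit of period $T$. On $((0,\infty)\times M,\ R\alpha)$ take $H=-h(R)$, where $h'=T$ and $h''>0$ at some level. Then $y$ gives an embedded circle $\Gamma$ of fixed points of the time-one map. Its local Floer homology $SH_*(y)$ does not depend on $h$.

**Definition.** The orbit $y$ is an *SDM* if $SH_{\Delta(y)+n}(y)\ne0$.

This condition does not depend on the trivialization. The remark after Lemma 1 explains why it includes the SDMs of [GHHM].

## 3. Proof of Theorem B

Comparison with bump functions is due to Ginzburg [Gi], and the energy estimate on a shell comes from [GG09, He]. In [GHHM] one compares contact forms, which requires a simple orbit. We instead compare time-dependent Hamiltonians near the circle $\Gamma$, which is embedded whatever the multiplicity of $y$.

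### 3.1 Reduction

Choose $h$ convex, zero on $(0,\frac12]$, with $h'(1)=T$ and $h''(1)>0$. Make it affine on $[2,\infty)$, with a slope no integer multiple of which is a period. Put $H=-h(R)$ and $c=T-h(1)>0$, and let $\varphi$ be the time-one map.

A non-constant $k$-periodic orbit on the level $R$ has Reeb period $kh'(R)$ and action
$$k(Rh'-h)=kc+k\int_1^R s\,h''(s)\,ds .$$
If the action lies in $(kc,kc+\epsilon]$, then $R>1$ and the period lies in $(kT,kT+\epsilon]$. So the first assertion of Theorem B follows from this claim.

**Claim.** *For small $\epsilon$ and all large $k$, $H$ has a $k$-periodic orbit with action in $(kc,kc+\epsilon]$.*

The second assertion follows from the first. Suppose the simple periods are $a_1,\dots,a_N$, and take $\epsilon$ with $\sum2\epsilon/a_i<1$. Restrict $k$ to multiples of the denominators of those $T/a_i$ that are rational. By equidistribution, infinitely many such $k$ satisfy $\operatorname{dist}(kT,a_i\mathbb Z)>\epsilon$ for all the remaining $i$. For these $k$, no period lies in $(kT,kT+\epsilon]$.

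### 3.2 A local Hamiltonian

Choose symplectic coordinates $(\theta,p,z)\in\mathbb R/\mathbb Z\times\mathbb R\times\mathbb C^{n-1}$ near $\Gamma=\{p=0,\ z=0\}$.

**Lemma 1.** *Near $\Gamma$, the map $\varphi$ is the time-one flow of a Hamiltonian $S_t$ that vanishes on $\Gamma$ and is negative off $\Gamma$. At each point of $\Gamma$, the Hessian $Q$ of $S_t$ is independent of $t$ and generates a nilpotent linear vector field.*

*Proof.* By (F2), $D\varphi$ is unipotent along $\Gamma$. Hence $\zeta\mapsto w=\frac12(\zeta+\varphi(\zeta))$ is a diffeomorphism near $\Gamma$. The vector field $w\mapsto\varphi(\zeta)-\zeta$ is symplectic and vanishes on $\Gamma$. It therefore equals $X_S$ for a function $S$ with $S|_\Gamma=0$, the Poincaré generating function. Along $\Gamma$, the matrix
$$N=DX_S=2(D\varphi-1)(D\varphi+1)^{-1}$$
is nilpotent.

Put $\gamma_t=\mathrm{id}+\frac t2X_S$ and $\varphi_t=\gamma_t\circ\gamma_{-t}^{-1}$. This isotopy joins $\mathrm{id}$ to $\varphi$. Its velocity at $\gamma_t(w)$ is $(1-\frac t2DX_S)^{-1}X_S(w)$, which is the Hamiltonian vector field of $S_t=S\circ\gamma_t^{-1}$. Its linearization along $\Gamma$ is unipotent, so the mean index is zero. Since $y$ is an SDM, the local Floer homology of $S_t$ is non-zero in degree $n$.

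For $0<\sigma\le1$, the fixed points of $\varphi_\sigma$ are the critical points of $S$, that is, the points of $\Gamma$. So we may replace $\varphi$ by $\varphi_\sigma$ with $\sigma$ small. Now deform its Hamiltonian to $\sigma S$ through $\sigma S\circ\gamma_{s\sigma t}^{-1}$, $0\le s\le1$. The vector fields are $\sigma X_S+O(\sigma^2|X_S|)$. Along a one-periodic orbit $\zeta$ we get, for each $t_0$,
$$0=\int\dot\zeta\,dt=\sigma X_S(\zeta(t_0))+O(\sigma^2)\max_t|X_S(\zeta(t))| .$$
Thus $\zeta$ lies in $\Gamma$, and $\Gamma$ stays uniformly isolated.

By (F2), the local Morse homology of $S$ at $\Gamma$ is non-zero in degree $2n$. So the exit set of a connected isolating block for $-\nabla S$ is its whole boundary. Every downward gradient line in the block then comes from $\Gamma$, and $S<0$ off $\Gamma$.

Finally, $Q=d^2S\le0$, and $N$ is $Q$-skew and nilpotent. So $N$ induces zero modulo $\ker Q$. Hence $Q\circ D\gamma_t^{-1}=Q$. ∎

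*Remark.* Suppose instead that the return map of $y$ is an SDM in the sense of [GHHM, §2.2]. It is then generated by a Hamiltonian $G_t$ with a strict maximum $0$ at the origin and small Hessian. In flow-box coordinates near a point of $\Gamma$, the map $\varphi$ is generated by $TR-h(R)-c+RG_t(z/\sqrt R)$, which is negative off $\Gamma$. The Hamilton–Jacobi equation gives $S<0$ off $\Gamma$. By the identification with local Morse homology above, $y$ is an SDM in our sense.

Since the linearized return map is unipotent, all iterates of $y$ are isolated [GG10].

### 3.3 Moving coordinates

Let $\rho=\pi(p^2+|z|^2)$ and $U=\{\rho<4\rho_0\}$, with $\rho_0$ small. Let $\tau:[0,1]\to[0,1]$ be non-decreasing, onto, and constant near the endpoints. Put $L_t=\tau'(t)S_{\tau(t)}$, cut off away from $U$. Extend $L$ and $\tau'$ periodically in $t$.

The maps $\Theta^t=\varphi_H^t\circ(\varphi_L^t)^{-1}$ satisfy $\Theta^1=\mathrm{id}$ on $U$, so they form a smooth loop of embeddings of $U$. We use them as time-dependent coordinates. In these coordinates the flow and Floer equation of $H$ become those of $L$. On $k$-periodic loops contractible in $U$, we have $\mathcal A_H=kc+\mathcal A_L$. To *replace $L$ by $F$* means to add $(F-L)\circ(\Theta^t)^{-1}$ to $H$.

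Take $J$ flat, in these coordinates, on the shell $Y=\{2\rho_0\le\rho\le3\rho_0\}$. Take it fixed and cylindrical on $\{R\le\frac12\}$ and $\{R\ge2\}$. By the monotonicity lemma there is $e_0>0$, independent of $k$, such that a holomorphic curve crossing $Y$ or $\{\frac14\le R\le\frac12\}$ has area greater than $e_0$.

All our Hamiltonians are constant on $\{R\le\frac12\}$, and the maximum principle applies at infinity. So (F1) holds for intervals near $kc$ of length less than $e_0$. We use ungraded complexes. Only orbits contractible in $U$ need degrees, and these are given by the coordinates.

### 3.4 Proof of the Claim

Fix $\epsilon<\min(\rho_0/4,\,e_0/2)$ and put $\delta=\epsilon/4$.

**Step 1: two profiles.** Choose smooth functions $f_0,f_1$ of $\rho$ as follows.

* $f_1$ is convex, equals $\delta-\frac32\rho$ on $[0,\rho_0]$, and is constant on $[2\rho_0,\infty)$.
* $f_0$ vanishes on $[0,\delta/3]$, is concave on $[0,\delta]$, and equals $f_1$ on $[\delta,\infty)$.

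Then $f_0\le f_1\le f_0+\delta$.

The contractible one-periodic orbits of a function $f(\rho)$ are the points of $\Gamma$, the constants where $f'=0$, and the orbits in $\{p=0\}$ where $f'\in\mathbb Z$. Their action is $f-\rho f'$. For both profiles, orbits with $\rho\ge\delta$ have $f'\in\{-1,0\}$ and action at most $\delta-\rho_0/2$. This is below $-\epsilon$, even after adding $3\delta$. The other orbits are:

* for $f_1$, only $\Gamma$;
* for $f_0$, the constants of action $0$ around $\Gamma$, and orbits with $f_0'=-1$ and action at least $\delta/3$.

**Step 2: the Hamiltonians.** For a function $f$ on $U$, write $[f]=\tau'(t)f/k$. Its time-$k$ flow is the reparametrized time-one flow of $f$. By Lemma 1, $[f_0]\ge L$ on $U$ for all large $k$. Fix such a $k$ and suppose the Claim fails for it.

Let $F^i$ be obtained by replacing $L$ by $\chi[f_i]+(1-\chi)L$. Here $0\le\chi\le1$ is supported in $U$ and equals $1$ on $\{\rho\le3\rho_0\}$. Then
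$$F^0+3\delta/k\ >\ F^1+\delta/k\ >\ F^0\ \ge\ H. \tag{1}$$
Choose $\epsilon'\in(0,\epsilon)$ so that $2\epsilon'$ is a small energy for $(H,\Gamma)$ in the sense of (F2). Put $I=(kc-\epsilon',kc+\epsilon)$.

Add $[W]$ to all the Hamiltonians, where
$$W=-\eta\rho+\eta'\cos2\pi\theta,\qquad 0<\eta'\ll\eta\ll1 .$$
The first term is cut off inside $\{\delta<\rho<\rho_0\}$, and the second close to $\Gamma$. Let $x_0,x_1\in\Gamma$ be the points $\theta=0$ and $\theta=\frac12$.

At $x_0$, the forms $skQ+d^2W$, $0\le s\le1$, are negative definite. Their linear vector fields have small eigenvalues, being close to nilpotent ones. So $x_0$ is a non-degenerate orbit of index $n$ for both $F^0$ and $H$, with the same action.

Finally, make tiny generic perturbations for non-degeneracy and transversality. We keep (1), leave the Hamiltonians unchanged near $x_0$, and leave $F^i$ and $J$ unchanged on $Y$. This is possible because $H$ can be perturbed downward and the constant orbits in $Y$ have action outside $I$. We keep the same notation.

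**Step 3: $x_0$ is a boundary in $CF^I(F^0)$.** The first three Hamiltonians in (1) are spatially constant on $Y$, and we choose the homotopies between them likewise. Solutions are holomorphic in $Y$ and have energy less than $e_0$, so they cannot cross $Y$. Hence the orbits in $\{\rho<2\rho_0\}$ that are contractible in $U$ span subcomplexes $C(\cdot)$. These are preserved by continuation maps and chain homotopies. Consider
$$C(F^0+3\delta/k)\longrightarrow C(F^1+\delta/k)\longrightarrow C(F^0).$$

In the first complex, Step 1 shows that the only generator with smaller action than $x_0$ is $x_1$. These two generators come from the Morse–Bott circle $\Gamma$ of $f_0-\eta\rho$. So $\partial x_0=0$ by (F2).

The middle complex has only the generators $x_0$ and $x_1$. Each $z$-coordinate has rotation number close to $\frac32$ and contributes $3$ to the index. The degrees are therefore $3n-2$ and $3n-3$, and both exceed $n$ because $n\ge2$.

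So the composite map kills the degree $n$ cycle $x_0$. By (F1) it is chain homotopic to a map sending $x_0$ to $x_0$. Hence $x_0$ is a boundary.

**Step 4: contradiction.** Let $\Phi:CF^I(F^0)\to CF^I(H)$ be the continuation map of a monotone homotopy that is linear near $x_0$. A solution from $x_0$ to $x_0$ has zero energy, so it is constant. The constant solution is regular, as in [KL]: its index is zero, and the same energy identity for the linearized equation shows that the kernel is zero. Thus $x_0$ occurs in $\Phi(x_0)$ with coefficient $1$. By Step 3, $\Phi(x_0)$ is a boundary.

Since the Claim fails, all generators of $CF^I(H)$ have action within $\epsilon'$ of $kc$. So a generator whose boundary contains $x_0$ lies near $\Gamma$ and has index $n+1$. But $\Gamma$ has mean index zero, so nearby orbits have index at most $n$. This contradiction proves the Claim and Theorem B. ∎

## 4. Floer theory on the symplectization of the bundle

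We return to the prequantization bundle, with $n=m+1$. Put $X=(0,\infty)\times M$ and $\lambda=r\alpha_0$. The circle action $\psi^t$ is the flow of $-r$.

View $X$ as the complement of the zero section $B$ in the associated line bundle $E$, with $r=\pi|w|^2$ for a fibre coordinate $w$. A compatible structure $J_B$ on $B$ and multiplication by $i$ in the fibres define an almost complex structure $J_0$ on $E$. The projection $\pi$ is holomorphic, and $B$ is a complex hypersurface with $B\cdot A=-\omega(\pi_*A)$.

In cases (a) and (c), choose $J_B$ without non-constant spheres. We call these the *sphere-free* cases. In case (b), choose $J_B$ generic. Then the union $Z\subset B$ of the non-constant spheres is covered by images of countably many manifolds of dimension at most $2m-4$.

We use Hamiltonians equal to $a_-r+b_-$ near $r=0$ and to $a_+r+b_+$ near infinity, with fixed irrational $a_\pm$. We take $J=J_0$ outside a compact subset of $X$.

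Besides cylinders we use pairs of pants $\Sigma$ with ends of periods $k$, $l$ and $k+l$. Fix a map $t:\Sigma\to\mathbb R/\mathbb Z$ that is standard on the ends. For a one-periodic $K$, the equation is $(du-X_{K_t}\otimes dt)^{0,1}=0$, up to small compactly supported perturbations.

**Lemma 2.**

1. *In the sphere-free cases, solutions of bounded energy with ends in $X$ stay in a compact subset of $X$.*
2. *In case (b), for generic data, the same holds for the moduli spaces of dimension at most one used in (F1), provided the output has period $k$ and action greater than $kb_-$.*

*Proof.* Where the data are standard, the equation gives
$$-d(\log r\circ u)\circ j=4\pi\,(u^*\alpha_0+a_\pm dt). \tag{2}$$
So $\log r\circ u$ is subharmonic there, and $r\circ u$ is bounded above.

Near $r=0$, replace $r$ in $\lambda$ and in the Hamiltonian by an increasing function that equals $r+\text{const}>0$ near $0$. This changes neither the equation nor, by Stokes' theorem, the energy. The new symplectic form extends over $E$, so Gromov–Floer compactness applies in $E$.

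A non-constant sphere in $E$ has $B\cdot A<0$, so it lies in $B$. The only new periodic orbits are the points of $B$. Let $u_\nu$ be a sequence of solutions in $X$ converging to a broken solution in $E$. By positivity of intersections, a component not contained in $B$ meets $B$ only where a sphere bubbles off. It remains to exclude spheres and breaking along points of $B$.

*Part 1.* There are no spheres. Components contained in $B$ are holomorphic, hence constant. Suppose that breaking occurs at $b\in B$. Take a maximal connected part of the limit mapped to $b$.

On each adjacent end, the circle average of $\log r$ tends to $-\infty$. Choose a circle $C_i$ far along that end, at which this average increases in the direction away from the puncture. For large $\nu$, the circles $C_i$ bound a region $\Sigma_\nu$ of the domain that $u_\nu$ maps near $b$.

Let $w_i$ be the winding number of the fibre coordinate along $C_i$, with the boundary orientation. By (2),
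$$w_i+a_-\textstyle\int_{C_i}dt>-o(1),$$
where the error tends to zero as the circle moves along the end. The left side is at a fixed positive distance from $0$, because $a_-$ is irrational and $\int_{C_i}dt$ is a non-zero integer. So it is positive. But $u_\nu(\Sigma_\nu)$ avoids $B$, so these numbers sum to zero. This is a contradiction.

*Part 2.* Every loop $u_\nu(s,\cdot)$ has action, computed with the original data, at least that of the output. Loops converging to a point of $B$ have action tending to $kb_-$. So there is no breaking along $B$.

Suppose spheres of total class $A$ appear. The cylinders of the limit then meet $B$ at $\ell\ge1$ points of $Z$, with orders $m_i$ satisfying $\sum m_i=-B\cdot A$. Since $c_1(TE)(A)=B\cdot A$, their total index exceeds that of $u_\nu$ by $2\sum m_i$.

Contact of order $m_i$ at some point of $Z$ has codimension at least $2(m_i-1)+4$. These conditions are cut out transversely by varying $J$ in a compact part of $X$, which each cylinder visits; see [CM, §6]. So the dimension drops by at least $2\ell$, and no such limit exists. ∎

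Let $HF_*(K,k)$ denote the Floer homology of contractible $k$-periodic orbits in $X$. Orbits carry capping discs, taken modulo spheres of Chern number zero. The action does not depend on the capping. For a non-zero class $\sigma$, let $c(\sigma)$ be the infimum of the action levels at which it is represented. Monotone continuation does not increase $c$.

By Lemma 2, the usual constructions (see [Sc] for the product) give the following.

* In the sphere-free cases, $HF_*(K,k)$ is defined and is invariant under compactly supported changes of $K$. There is a product $HF_n(K,k)\otimes HF_n(K,l)\to HF_n(K,k+l)$. It commutes with continuation and respects the action filtrations, so $c(\sigma\sigma')\le c(\sigma)+c(\sigma')$.
* In case (b), $HF_*^{(v,\infty)}(K,k)$ is defined for $v>kb_-$ and satisfies (F1).

## 5. Proof of Theorem A

After changing sign and rescaling, write $\alpha=\alpha_0/g$ with $1\le g\le G$ for a constant $G$. Then $\lambda=R\alpha$ with $R=rg$. Suppose that $\alpha$ has finitely many simple closed orbits $y_1,\dots,y_N$. We will find an SDM, contradicting Theorem B.

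The fibre class $\mathfrak f\in\pi_1(M)$ is central, and it has infinite order exactly in case (a). So in cases (b) and (c) we may assume that it has finite order $d$. In case (b) put $\kappa=0$.

In these two cases $c_1(TX)$ vanishes on $\pi_2(X)=\ker\omega|_{\pi_2(B)}$. If $d\mid k$, a disc bounding the $k$-fold fibre projects to a sphere of area $k$ and Chern number $\kappa k$. Therefore
$$\text{the loop }(\psi^t)_{0\le t\le k}\text{ shifts indices of contractible orbits by }2\kappa k. \tag{3}$$

### 5.1 The Hamiltonians

Choose non-decreasing cut-off functions $\chi_\pm:(0,\infty)\to[0,1]$. Let $\chi_-=0$ near $0$ and $\chi_-=1$ for $r\ge r_1$, where $r_1$ is small. Let $\chi_+=0$ for $r\le2$ and $\chi_+=1$ near infinity. As functions of $\log r$, take them to be translates of one slowly varying function. Put
$$P_g=\tfrac12r^2\bigl(1+(g^2-1)\chi_-+(G^2-g^2)\chi_+\bigr).$$
Then $P_1\le P_g\le P_G$. The functions $P_1$ and $P_G$ depend only on $r$ and are strictly convex. On $\{r_1\le r\le2\}$ we have $P_g=R^2/2$.

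Near both ends the three functions agree. Modify them there, in the same way, to be affine with irrational slopes near $0$ and infinity. Keep $P_1''$ and $P_G''$ positive between the affine parts. Define
$$K^+=r-P_1\ \ \ge\ \ K_t=r-P_g\circ\psi^t\ \ \ge\ \ K^-=r-P_G .$$
The flow of $K$ is $\psi^{-t}\circ\varphi^t_{-P_g}$. Its periodic orbits correspond to those of $-P_g$, with the same action $\int(r\partial_rP_g-P_g)\,dt$.

The function $P_g$ is conserved along orbits of $-P_g$. If such an orbit meets $\{r\ge2\}$, the integrand is at least $2$ along all of it. If it meets $\{r\le r_1\}$, the integrand is $O(r_1^2)$.

Put $\Lambda=[1/(2G^2),\,1/2]$. For small $r_1$, every $k$-periodic orbit with action in or near $k\Lambda$ therefore comes from $-R^2/2$. It corresponds to a closed Reeb orbit $y$ of some period $T$, and its action is
$$T^2/2k. \tag{4}$$
As an orbit of $K$, it is contractible exactly when $y$ lies in the class $\mathfrak f^k$.

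### 5.2 Classes of degree $n$

**Proposition 3.**

1. *In the sphere-free cases there are non-zero classes $\sigma_k\in HF_n(K,k)$ with $\sigma_k\sigma_l=\sigma_{k+l}$ and $c(\sigma_k)\in k\Lambda$.*
2. *In case (b), for each $k$ there are $v>kb_-$ and a non-zero class $\sigma_k\in HF_n^{(v,\infty)}(K,k)$ with $c(\sigma_k)\in k\Lambda$.*

*Proof.* Write $K^\pm=r-P$. Its contractible $k$-periodic orbits form Morse–Bott manifolds $M_j=\{kP'=j\}\cong M$, indexed by integers $j$ with $\mathfrak f^{\,j-k}=1$. An orbit in $M_j$ winds $j-k$ times around a fibre. The set of indices $j$ is the same for both signs, and the action increases strictly with $j$.

The manifold $M_k$ is the maximum set of $K^\pm$. Its action is $k/2$ for $K^+$ and $k/(2G^2)$ for $K^-$.

*Part 1.* With $J=J_0$ and Hamiltonians depending only on $r$, every solution projects to a holomorphic sphere in $B$. It therefore lies in one punctured fibre and conserves winding numbers. By compactness, conservation persists under small perturbations. So the complexes of $K^\pm$, and the continuation isomorphism between their homologies, split according to $j$.

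The summand $j=k$ is the local Floer homology of $M_k$, with one copy for each capping. Let $\sigma_k^+\in HF_n(K^+,k)$ be its fundamental class, with the constant capping.

To compute products, perturb $K^+$ near $\{r=1\}$ by a Morse function with one local maximum $x$. Then $x$ represents every $\sigma_k^+$. Pants with inputs $x,x$ end in the summand $k+l$ and have small energy. So their output has the constant capping, and in degree $n$ it must be $x$. The energy is then zero. The only solution is constant, and it is regular as in Step 4 of §3.4. Hence $\sigma_k^+\sigma_l^+=\sigma_{k+l}^+$.

Let $\sigma_k$ be the image of $\sigma_k^+$ in $HF_n(K,k)$. Its further image for $K^-$ is a non-zero element of the summand $j=k$. Monotonicity gives $k/(2G^2)\le c(\sigma_k)\le k/2$.

*Part 2.* Untwisting by the circle action turns $M_j$ into a Morse–Bott maximum. By (3) this does not change degrees. Perturb each $M_j$ by a Morse–Smale function with one local maximum. Then there are no generators of degree above $n$, and there is one generator $e_j^\pm$ of degree $n$ for each $j$.

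We show that $e_j^\pm$ is a cycle. The points of $M$ that flow down, possibly along broken lines, to critical points of coindex one form a finite graph. For a generic Morse function this graph avoids $\pi^{-1}(Z)$, which has codimension at least four.

The part of $\partial e_j^\pm$ on the same level is the Morse boundary of the fundamental class, so it vanishes. Suppose there are terms on another level for arbitrarily small perturbations, with $J\to J_0$. By Morse–Bott compactness [BO] and the proof of Lemma 2, the solutions converge to a chain of gradient segments and Floer cylinders in $E$, possibly with spheres attached. Let $u$ be the non-trivial cylinder nearest the output. Its negative end lies on the graph.

If $\pi\circ u$ is non-constant, it is a sphere, so that end lies over $Z$. If $\pi\circ u$ is constant, then $u$ lies in a fibre and its ends have different winding numbers. So $u$ meets $B$, necessarily at a bubble point, and again the end lies over $Z$. Both cases contradict the choice of the graph.

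Now choose $v$ slightly above $kb_-$ and outside the spectrum of $K$. By convexity, all orbits along the linear homotopy from $K^+$ to $K^-$ have action greater than $v$. So the $e_j^\pm$ form bases of the outer groups in
$$HF_n^{(v,\infty)}(K^+,k)\to HF_n^{(v,\infty)}(K,k)\to HF_n^{(v,\infty)}(K^-,k),$$
and the composite is an isomorphism by (F1).

By dimension, some class in $\operatorname{span}\{e_j^+:j\le k\}$ has image outside $\operatorname{span}\{e_j^-:j<k\}$. Its image $\sigma_k$ in the middle group has $c(\sigma_k)\in k\Lambda$. ∎

### 5.3 Finding the SDM

Write $c_k=c(\sigma_k)=T_k^2/2k$, as in (4). The Floer homology in a small window around $c_k$ is the direct sum of the local homologies of the capped circles of action $c_k$. So one of these circles has non-zero local homology in degree $n$. Call such a circle a *carrier*.

By (F2), the mean index of a carrier satisfies
$$0\le\Delta\le2n .$$
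If $\Delta=0$, the corresponding Reeb orbit is an SDM. It remains to find such a carrier. In cases (a) and (c) we adapt the subadditivity idea of [GG19]; compare [FP].

In cases (b) and (c), restrict to $k\in d\mathbb N$. A carrier then comes from a contractible iterate of some $y_i$. The ratio $\mu_i$ of mean index to period is the same for all contractible iterates of $y_i$. By (3),
$$\Delta=\mu_iT_k-2\kappa k. \tag{5}$$

**Case (b).** Here $\kappa=0$ and $T_k\ge k/G\to\infty$. Since $\Delta$ is bounded and there are finitely many $\mu_i$, carriers have $\mu_i=0$ for large $k$. Then $\Delta=0$.

**Case (c).** The sequence $c_k$ is subadditive, so $c_k/k$ converges to its infimum. Hence $T_k/k$ converges to some $T_*>0$, and $T_k\ge kT_*$ for all $k$.

Divide (5) by $k$ and let $k\to\infty$. As there are finitely many $\mu_i$, carriers satisfy $\mu_iT_*=2\kappa<0$ for large $k$. Therefore
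$$\Delta=\mu_i(T_k-kT_*)\le0,$$
and so $\Delta=0$.

**Case (a).** If $y_i^{\,j}$ lies in the class $\mathfrak f^k$, then $j/k$ depends only on $i$, because $\mathfrak f$ is central and has infinite order. By (4), $c_k/k$ takes finitely many values. Let its minimum be attained at $k=q$. Subadditivity gives $c_{jq}=jc_q$ for all $j$.

Let $V_j$ be the degree $n$ Floer homology of period $2^jq$ in a small window around $2^jc_q$. The product induces maps $V_j\otimes V_j\to V_{j+1}$. Represent $\sigma_q$ just above the level $c_q$, and let $a_0\in V_0$ be the image of this representative. Put $a_{j+1}=a_j^2$. Then $a_j$ is the image of a representative of $\sigma_{2^jq}$. It is non-zero, since otherwise $c_{2^jq}<2^jc_q$.

As the perturbations tend to zero, the pants defining these products converge to solutions of zero energy. Such a solution satisfies $du=X_K\otimes dt$, so it follows a single orbit. Its two inputs are that orbit, with possibly different cappings, and its output is the second iterate with the glued capping. Thus the mean index of the output is the sum of the mean indices of the inputs.

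By induction, each carrier occurring in $a_j$ has mean index equal to a sum of $2^j$ mean indices of carriers occurring in $a_0$. These summands lie in a fixed finite subset of $[0,2n]$, and their sum is at most $2n$. For large $j$, one of them is zero.

In every case $\alpha$ has an SDM. This contradicts Theorem B and proves Theorem A. ∎
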